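\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
\Large\textbf{Exact recovery of a spin lattice and its couplings\\ from the energy spectrum}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textbf{Abstract.} We prove that almost every nearest neighbour spin-$\frac12$ Hamiltonian on a periodic hypercubic lattice is determined by its eigenvalues, up to single-site unitaries, lattice symmetries and transposition. This holds in every dimension $D\ge2$ and for all side lengths at least $40$. For generic couplings the eigenvalues also determine the dimension and the side lengths. This settles, for these lattices, the geometric form of the ``locality from the spectrum'' conjecture of Cotler, Penington and Ranard. We view the spectrum of an Ising Hamiltonian as a linear model with unknown design over a finite alphabet. Exact recovery of this design leads to one quantum Hamiltonian without isospectral partners. A path expansion then shows that the spectral map has no critical hypersurface, which carries uniqueness to almost all couplings.
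\end{quote}

\section{Introduction}
Nearest neighbour spin systems are basic models of many-body physics. One places a qubit at each of the $n$ sites of a torus $\Gamma=\Z_{N_1}\times\dots\times\Z_{N_D}$ and considers
\begin{equation}\label{eq:H}
H=\sum_{v}h_v\cdot\sigma_v+\sum_{uv}\sigma_u^\top K_{uv}\,\sigma_v .
\end{equation}
Here $\sigma_v=(X_v,Y_v,Z_v)$ are the Pauli matrices at $v$, the second sum runs over the edges, $h_v\in\R^3$ and $K_{uv}=K_{vu}^\top\in\R^{3\times3}$. Ordinarily the sites and the lattice are given in advance. We suppose instead that only the $2^n$ eigenvalues of $H$ are observed, and ask for $\Gamma$, $h$ and $K$.

For special couplings this is impossible, because dualities such as those of Kramers--Wannier and Jordan--Wigner produce different local Hamiltonians with the same spectrum. Cotler, Penington and Ranard \cite{CPR} conjectured that dualities are exceptional: within a given locality class, almost every Hamiltonian should be determined by its spectrum up to the obvious symmetries. They single out geometric locality, such as nearest neighbour interaction on a lattice, as the case of main interest. We prove the conjecture for the class \eqref{eq:H} in every dimension $D\ge2$.

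\subsection{Notation}
We write $V_\Gamma$ for the real vector space of the operators \eqref{eq:H}. Its dimension is $3n+r$ with $r:=9Dn$. The vector of ordered eigenvalues is $\lambda(H)$, and $\norm{H}^2=2^{-n}\Tr H^2$ is the sum of the squared coefficients in \eqref{eq:H}. Euclidean norms are written $|\cdot|$, and $x\cdot y=x^\top y$ also for complex vectors. The lattice unit vectors are $e_1,\dots,e_D$, and $u\sim v$ denotes adjacency.

A function of $z\in\{\pm1\}^\Gamma$ is identified with its multilinear polynomial. We put $z_T=\prod_{v\in T}z_v$, $\partial_vf=(f|_{z_v=1}-f|_{z_v=-1})/2$ and $\partial_T=\prod_{v\in T}\partial_v$. Implied constants may depend on the lattice.

\subsection{Applications}
The spectrum is the only basis-independent information in a Hamiltonian. The conjecture therefore says that a decomposition into locally interacting subsystems, if one exists, need not be supplied as additional structure \cite{CPR}. The same question arises when couplings are fitted to thermodynamic measurements, since the partition function depends only on the spectrum \cite{SL}.

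\subsection{Two simplifications}
We omit multiples of the identity in \eqref{eq:H}, as they can be read off from the trace. Moreover, \emph{torus} will always mean that all $N_i\ge40$, so that the paths in our proofs do not wrap around. This constant has not been optimized.

\subsection{Identifiability and perturbation stability}
Our starting point is an idea of Behr and Munk \cite{BM}. They study mixtures $\Pi A\omega$, where $A$ lists all words over a finite alphabet and both the selection matrix $\Pi$ and the weights $\omega$ are unknown. If different words give separated values, the words can be decoded successively, starting from an extreme value. The decoding stays exact under small perturbations, and what remains is a problem with known design.

An Ising Hamiltonian
\begin{equation}\label{eq:ising}
H_J=\sum_vJ_vZ_v+\sum_{uv}J_{uv}Z_uZ_v
\quad\text{has eigenvalues}\quad
E_J(z)=\sum_vJ_vz_v+\sum_{uv}J_{uv}z_uz_v .
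\end{equation}
Its spectrum is thus a mixture $\Pi AJ$ over the alphabet $\{\pm1\}$, with an unknown permutation $\Pi$. We decode the lattice from the largest of these values. Separation then attaches a word $z$ to each eigenvalue of every nearby Hamiltonian. With these labels we can take discrete derivatives of the spectrum in $z$, and these isolate individual edges and paths.

\subsection{Theory}
Two difficulties have no counterpart in the linear model. A competitor need not be diagonal, or close to $H$. We deal with this by working near a Hamiltonian that is extremal for a spectral inequality. Furthermore, a typical $H$ is far from all Ising Hamiltonians, so uniqueness has to be transported through $V_\Gamma$. New partners could appear on crossing a hypersurface where the spectral map is singular. We show that no such hypersurface exists. This requires an analysis of the points at which the alphabet values fail to be separated.

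\subsection{Related work}
The closest work is \cite{CPR}. There the conjecture is reduced, by algebraic geometry, to finding a suitable example for each system size. Such an example is found numerically for short translation-invariant chains. The plan of combining one example with a continuation argument is theirs. Our continuation takes place over the reals and does not use their theorems. We know of no earlier proof for a geometrically local class at arbitrarily large size. The space $V_\Gamma$ is a null set among Hamiltonians with all-to-all $k$-body interactions, so statements about generic members of that class do not apply to it.

Schmidt and Luban \cite{SL} construct isospectral families of small Heisenberg clusters. Qi and Ranard \cite{QR} recover a local Hamiltonian from an eigenvector, which presupposes the decomposition into sites. Stoica \cite{St} stresses that unitaries commuting with $H$ change this decomposition. They leave the coefficients in \eqref{eq:H} unchanged and are regarded as trivial here, as in \cite{CPR}.

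We use linked cluster expansions \cite{GSH} and a correlation bound obtained from anticommuting observables \cite{TG,WG}. Our way of reading couplings from path amplitudes is borrowed from realization theory \cite{HK}. Standard facts on perturbation theory and semialgebraic sets can be found in \cite{Ka,BCR}.

\subsection{Organization of the paper}
Section \ref{sec:model} states the main theorem. Section \ref{sec:two} constructs a Hamiltonian without partners, and Section \ref{sec:crit} bounds the critical set. Section \ref{sec:concl} discusses what remains open. The proofs are collected in Section \ref{sec:proofs}.

\section{Model assumptions and identifiability}\label{sec:model}
Conjugation by single-site unitaries is the action of $G=SO(3)^\Gamma$ given by $h_v\mapsto g_vh_v$ and $K_{uv}\mapsto g_uK_{uv}g_v^\top$. Transposition acts by the same formula with $g_v=\diag(1,-1,1)$ for all $v$. Following \cite{CPR}, we call $H\in V_\Gamma$ and $H'\in V_{\Gamma'}$ \emph{equivalent} if they differ by a graph isomorphism $\Gamma'\to\Gamma$, an element of $G$ and possibly transposition.

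\begin{theo}[Exact recovery]\label{th:main}
Let $\Gamma$ be a torus of dimension $D\ge2$ with $n$ sites. There is a proper algebraic subset $\cN_\Gamma\subset V_\Gamma$ such that every $H\in V_\Gamma\setminus\cN_\Gamma$ admits constants $\eps_H,C_H>0$ with the following property. Let $\Gamma'$ be a torus of dimension at most $D$ with $n$ sites, and let $H'\in V_{\Gamma'}$ satisfy $|\lambda(H')-\lambda(H)|<\eps_H$. Then
\[
\Gamma'\cong\Gamma\qquad\text{and}\qquad\norm{H''-H}\le C_H\,|\lambda(H')-\lambda(H)|
\]
for some $H''\in V_\Gamma$ equivalent to $H'$. In particular, if $\lambda(H')=\lambda(H)$, then $H'$ is equivalent to $H$.
\end{theo}

No genericity is required of $H'$. If both Hamiltonians are generic, the theorem can be applied to the one of larger dimension, which gives the following.

\begin{cor}[Geometry from the spectrum]
Let $\Gamma,\Gamma'$ be tori of any dimensions $D,D'\ge2$. If $H\in V_\Gamma\setminus\cN_\Gamma$ and $H'\in V_{\Gamma'}\setminus\cN_{\Gamma'}$ are isospectral, then $\Gamma\cong\Gamma'$ and $H$ is equivalent to $H'$.
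\end{cor}

Although there are $2^n$ eigenvalues, a linear number of thermal measurements suffices.

\begin{cor}[Thermal data]\label{cor:thermal}
Let $H\in V_\Gamma\setminus\cN_\Gamma$. For almost all $(\beta_0,\dots,\beta_r)\in(0,\infty)^{r+1}$ the following holds. If $\Gamma'$ is as in Theorem \ref{th:main}, $H'\in V_{\Gamma'}$ and $\Tr e^{-\beta_jH'}=\Tr e^{-\beta_jH}$ for all $j$, then $H'$ is equivalent to $H$.
\end{cor}

\begin{remark}
The exceptional set cannot be omitted. Conjugating $\sum_vJ_vZ_v$ by an arbitrary unitary on two adjacent sites gives a continuum of inequivalent isospectral elements of $V_\Gamma$.
\end{remark}

\section{A two-step construction}\label{sec:two}
From now on $\Gamma$ is fixed and $D\ge2$. Let $\cV$ be the disjoint union of the spaces $V_{\Gamma'}$ over the finitely many tori with the same $n$ and $D$. We call $H$ \emph{rigid} if every isospectral $H'\in\cV$ is equivalent to $H$. The first step decodes an Ising Hamiltonian, allowing for quantum competitors.

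\begin{theo}[Rigid Ising Hamiltonians]\label{th:ising}
There is a nonempty open set $\mathcal O$ of vectors $J$, all of whose entries are within $1/(10D)$ of $1$, such that $H_J$ is rigid for every $J\in\mathcal O$.
\end{theo}

The spectrum is encoded by the proper polynomial map
\[
\phi(H)=(\Tr H^m)_{m=1}^{2^n}.
\]
Generic $G$-orbits have dimension $3n$, as the proof of Theorem \ref{th:main} will show, so $d\phi$ has rank at most $r$. We call $H$ \emph{regular} if this rank equals $r$ and the stabilizer of $H$ in $G$ is trivial. Ising Hamiltonians are not regular. The second step repairs this by an explicit off-diagonal perturbation.

\begin{theo}[A rigid regular point]\label{th:point}
The space $V_\Gamma$ contains a Hamiltonian that is rigid and regular.
\end{theo}

\section{The critical set}\label{sec:crit}
The next theorem allows us to pass from one Hamiltonian to almost all.

\begin{theo}[No critical hypersurface]\label{th:crit}
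The set of $H\in V_\Gamma\otimes\C$ at which $d\phi$ has rank less than $r$ has complex codimension at least two.
\end{theo}

The proof works at weak coupling. There, the joint dependence of an eigenvalue on two distant spins is to leading order a product of couplings along the geodesics between them. Straight paths determine these couplings up to a linear change of coordinates at each site. Paths with a corner force that change to be a rotation. This is the main place where $D\ge2$ is needed.

\section{Conclusion and discussion}\label{sec:concl}
On square, cubic and higher-dimensional tori, generic nearest neighbour qubit systems have no dualities within their class, and their spectra identify the lattice. Three cases are not covered: the chain $D=1$, translation-invariant couplings, and arbitrary competitors on other graphs or on tori of higher dimension. We also give no efficient algorithm, and no bound on $\eps_H$ or $C_H$ in terms of $n$.

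\section{Proofs}\label{sec:proofs}
After rotating its fields onto the third axis, every element of $V_\Gamma$ has the form $H_J+W$ with
\[
W=W(B,C)=\sum_vw_v(Z)\cdot\tau_v+\sum_{uv}\tau_u^\top C_{uv}\tau_v,
\qquad w_v(z)=\sum_{u\sim v}b_{vu}z_u .
\]
Here $\tau_v=(X_v,Y_v)$, $B=(b_{vu})$ with $b_{vu}\in\R^2$, and $C_{uv}\in\R^{2\times2}$. Let $z^v$ and $z^{uv}$ denote $z$ with the indicated spins flipped, and put $\xi_v=(1,iz_v)$. The only nonzero matrix elements of $W$ are
\begin{equation}\label{eq:elements}
\langle z^v|W|z\rangle=w_v(z)\cdot\xi_v,\qquad
\langle z^{uv}|W|z\rangle=\xi_u^\top C_{uv}\xi_v .
\end{equation}
In terms of the entries $c_{ij}$ of $C_{uv}$,
\begin{equation}\label{eq:alpha}
\alpha_{uv}:=|\xi_u^\top C_{uv}\xi_v|^2=(c_{11}-z_uz_vc_{22})^2+(c_{12}+z_uz_vc_{21})^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:ising}]
\emph{Step 1: an extremal Hamiltonian.} Let $H_{\mathbf 1}$ be \eqref{eq:ising} with all coefficients equal to one, and put $p=n+Dn$. Then $\norm{H_{\mathbf1}}^2=\lambda_{\max}(H_{\mathbf1})=p$.

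In any state, pairwise anticommuting Hermitian unitaries $A_j$ satisfy $\sum_j\langle A_j\rangle^2\le1$, because $(\sum_ja_jA_j)^2=\sum_ja_j^2$ for real $a_j$. Let $v_1,v_2,v_3$ be distinct neighbours of $u$. The $27$ operators $\sigma_u^a\sigma_{v_j}^b$ split into three anticommuting families according to $a-j$ modulo $3$. Hence their squared expectations sum to at most $3$. Averaging over triples of neighbours and summing over $u$ gives
\[
\sum_{uv}\sum_{a,b}\langle\sigma_u^a\sigma_v^b\rangle^2\le Dn .
\]
Also $\sum_v|\langle\sigma_v\rangle|^2\le n$, with equality only for pure product states. By the Cauchy--Schwarz inequality, $\lambda_{\max}(H')\le\sqrt p\,\norm{H'}$ on $\cV$.

If $H'$ is isospectral to $H_{\mathbf1}$, equality holds. Its top eigenvector is then a product state, which we rotate to $z=(1,\dots,1)$. Its coefficients are proportional to the expectations in that state. So $H'$ is a rotation of the Hamiltonian $H_{\mathbf1}$ of its own torus.

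\emph{Step 2: a quantitative version.} Put $\rho_v(\kappa)=\kappa_v+\sum_{u\sim v}\kappa_{uv}$. Choose rationally independent numbers $U_{uv}$, and define $U_v$ by $\rho_v(U)=0$. Consider a sequence
\[
H=H_{\mathbf1+\kappa},\qquad\kappa=\eps(U+o(1)),\qquad\eps\downarrow0,
\]
and isospectral $H'\in\cV$. It suffices to show that $H'$ is equivalent to $H$ along a subsequence. Indeed, the set $\{\mathbf1+\eps(U+x):0<\eps<\eps_0,\ |x|<\eps_0\}$ then serves as $\mathcal O$ for some small $\eps_0$.

By Step 1 and compactness, we may assume that $H'=H_{\mathbf1+\kappa'}+W$ on a fixed torus $\Gamma'$, where $\kappa'\to0$ and $\eta:=\norm W\to0$. Flipping one spin of the top state lowers the energy by $4D+2+o(1)$, and flipping an edge lowers it by $8D+o(1)$. We have $|w_v|^2\le2D\sum_u|b_{vu}|^2$ and $\alpha_{uv}\le2|C_{uv}|^2$. Second order perturbation theory therefore gives
\[
\lambda_{\max}(H')\le E_{\mathbf1+\kappa'}(1,\dots,1)+\Big(\frac D{2D+1}+o(1)\Big)\eta^2 .
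\]
Evaluating the spectral invariant $\norm\cdot^2-2\lambda_{\max}+p$ at $H'$ and $H$, we obtain
\begin{equation}\label{eq:extremal}
|\kappa'|^2+\Big(\frac1{2D+1}-o(1)\Big)\eta^2\le|\kappa|^2 .
\end{equation}
In particular $|\kappa'|+\eta=O(\eps)$.

\emph{Step 3: decoding the lattice.} Identify a word with its set $X$ of negative spins. Its energy under $H_{\mathbf1}$ is $p-2c(X)$, where $c(X)$ is $|X|$ plus the number of edges leaving $X$. Connected sets of size $0,1,2,3$ have $c(X)=0,\,2D+1,\,4D,\,6D-1$.

No other set takes one of these values. Disconnected sets of size two or three give $4D+2$, $6D+1$ or $6D+3$. If $|X|\ge4$, then $X$ meets at least $3D-2$ lattice lines. If it contains no whole line, each of them supplies two outgoing edges, so $c(X)\ge6D$. If $X$ contains a whole line, each of the at least $40(D-1)$ lines crossing it supplies two outgoing edges or two further sites, and again $c(X)\ge6D$.

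For $k\le3$, call the span of the connected sets of size $k$ \emph{level $k$}. We use the following bound \cite{LL}. If the two diagonal blocks of a Hermitian matrix have spectra at distance $g>0$, then deleting the off-diagonal block $M$ and its adjoint moves each ordered eigenvalue by at most $\|M\|_{\rm op}^2/g$. It follows that the compressions of $H'$ and $H$ to each level have the same eigenvalues up to $O(\eta^2)$. Apart from the constant of the level, the diagonal entries for $H$ are
\begin{equation}\label{eq:levels}
E_\kappa(X)=E_\kappa(\emptyset)-2\sum_{v\in X}\rho_v(\kappa)+4\sum_{uv\subset X}\kappa_{uv},
\end{equation}
and likewise for $H'$.

Level $0$ gives $E_{\kappa'}(\emptyset)=E_\kappa(\emptyset)+O(\eta^2)$. In level $1$, subtract the constant of the level and $E_\kappa(\emptyset)$. Let $a,a'$ be the resulting diagonals for $H,H'$, and let $\theta$ be the Frobenius norm of the off-diagonal part for $H'$. Then
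\begin{equation}\label{eq:levelone}
|a'|^2+\theta^2=|a+O(\eta^2)|^2,\qquad|a|=o(\eps).
\end{equation}
Thus $\theta=o(\eps)$ and $\rho_v(\kappa')=o(\eps)$. An off-diagonal entry within a level moves one negative spin along an edge. By \eqref{eq:elements} it also occurs in level $1$, so it is $O(\theta)$.

Along a subsequence $\kappa'/\eps\to U'$, with $\rho_v(U')=0$. Level $2$ shows that the edge values of $U'$ are those of $U$, which defines a bijection of the edge sets. Level $3$ shows that the sums over pairs of adjacent edges agree as multisets. By rational independence, the bijection preserves adjacency in both directions. For connected graphs with more than four vertices, such a bijection is induced by an isomorphism \cite{Wh}. We may therefore assume $\Gamma'=\Gamma$ and $\delta:=|\kappa'-\kappa|=o(\eps)$.

\emph{Step 4: exactness.} In levels $2$ and $3$ the diagonal entries are separated by a constant times $\eps$. Hence the eigenvalues of $H$ and $H'$ carry the same labels $X$, and the bound from \cite{LL} gives
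\[
|E_{\kappa'-\kappa}(X)|\lesssim\theta^2/\eps+\eta^2
\]
for connected $X$ of size $0$, $2$ or $3$. These values determine $\kappa'-\kappa$ linearly. Indeed, for a path $u,v,w$, formula \eqref{eq:levels} gives $E(uv)+E(vw)-E(uvw)-E(\emptyset)=-2\rho_v$, and then $E(uv)$ gives the edge value. So $\delta\lesssim\theta^2/\eps+\eta^2$.

Since $|a'-a|\lesssim\delta$, equation \eqref{eq:levelone} yields $\theta^2\lesssim|a|(\delta+\eta^2)+\eta^4=o(\eps)(\delta+\eta^2)$. Hence $\delta\lesssim\eta^2$. On the other hand, \eqref{eq:extremal} gives $\eta^2\lesssim\eps\delta$. Therefore $\delta=\eta=0$ eventually.
\end{proof}

We prepare the proof of Theorem \ref{th:point} with two lemmas. Let the entries of $J$ be rationally independent. Then the values $E_J(z)$ are distinct, and near $H_J$ each word $z$ labels an analytic eigenvalue $\lambda_z$. Put
\[
m_v=\sum_{u\sim v}J_{uv}z_u,\qquad\Delta_v=2z_v(J_v+m_v),\qquad\Delta_{uv}=\Delta_u+\Delta_v-4J_{uv}z_uz_v .
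\]
The last two are the differences $E_J(z)-E_J(z^v)$ and $E_J(z)-E_J(z^{uv})$. As $\Gamma$ has no triangles, perturbation theory gives $\lambda_z(H_J+W)=E_J+Q(W)+L(W)+O(\norm W^4)$, where
\[
Q=\sum_v\frac{|w_v|^2}{\Delta_v}+\sum_{uv}\frac{\alpha_{uv}}{\Delta_{uv}},\qquad
L=\sum_{uv}\Big(\frac{M_1}{\Delta_u\Delta_v}+\frac{M_2}{\Delta_u\Delta_{uv}}+\frac{M_3}{\Delta_v\Delta_{uv}}\Big),
\]
and
\begin{align*}
M_1&=2\re\big[(w_u(z)\cdot\xi_u)(\bar\xi_u^\top C_{uv}\xi_v)(w_v(z)\cdot\bar\xi_v)\big],\\
M_2&=2\re\big[(w_u(z)\cdot\xi_u)(\bar\xi_u^\top C_{uv}\bar\xi_v)(w_v(z^u)\cdot\xi_v)\big],\\
M_3&=2\re\big[(w_u(z^v)\cdot\xi_u)(\bar\xi_u^\top C_{uv}\bar\xi_v)(w_v(z)\cdot\xi_v)\big].
\end{align*}
Extend each edge $uv$ to a straight path $x,u,v,y$. This is the only path of length at most three from $x$ to $y$. So $\partial_x\partial_y$ annihilates all terms of $Q$ and $L$ except those of $uv$. Let $\fD$ be the list of the operators $\partial_x\partial_u\partial_v\partial_y$ over all edges. Since $\alpha_{uv}/\Delta_{uv}$ changes sign when both $z_u$ and $z_v$ are flipped, we have $\fD Q=0$.

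\begin{lem}\label{lem:second}
Suppose that $E_\kappa+\sum_vq_v/\Delta_v+\sum_{uv}a_{uv}/\Delta_{uv}=0$ for all $z$. Here $q_v$ is an even function of the spins adjacent to $v$, and $a_{uv}$ is a function of $z_uz_v$. Then $a_{uv}=0$, and $q_v=s_v(m_v^2-J_v^2)$ with constants $s_v$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:second}]
Fix all spins except $z_x,z_y$. Then $\Delta_{uv}=c+az_x+bz_y$ with $abc\ne0$, and
\[
\partial_x\partial_y\Delta_{uv}^{-1}=\frac c2\Big(\frac1{c^2-(a+b)^2}-\frac1{c^2-(a-b)^2}\Big)\ne0 .
\]
Hence $a_{uv}=0$. If $T$ consists of at least two neighbours of $v$, the monomial $z_vz_T$ can occur only in $q_v/\Delta_v$, because there are no triangles. So $q_v=(J_v+m_v)(f_0+f_1)$ with $f_0$ constant and $f_1$ linear. The odd part $J_vf_1+f_0m_v$ must vanish, which gives the claim.
\end{proof}

The term of $L$ belonging to $uv$ is trilinear in $b_u=(b_{ul})_l$, $C_{uv}$ and $b_v$. So $L$ is a linear function of the tensor $\Theta(B,C)=(b_u\otimes C_{uv}\otimes b_v)_{uv}$. The same is true of the \emph{symbol}
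\[
\sym_{uv}(l,m)=b_{ul}^\top C_{uv}b_{vm},\qquad l\sim u,\ l\ne v,\quad m\sim v,\ m\ne u .
\]

\begin{lem}\label{lem:third}
If the symbol is injective on a linear space of such tensors, then so is $\fD L$, for all $J$ outside a proper algebraic set.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:third}]
The matrix of $\fD L$ is rational in $J$, so one admissible $J$ suffices. Take distinct positive $J_v$, and $J_{uv}=s$ on all edges with $s$ small. Fix $uv$, and call the other neighbours of $u$ and $v$ outer sites. For $l,m$ as above put $T=\{x,l\}\cup\{y,m\}$. The coefficient of $z_uz_vz_T$ in $L$ is determined by $\fD L$, and only the edge $uv$ contributes to it.

Each numerator has degree at most two in the outer spins, and each outer spin taken from a denominator costs a factor $s$. So the coefficient is $O(s^{|T|-2})$. To this order we may keep only the parts of $M_1,M_2,M_3$ of degree two in the outer spins, and set $J_{uv}=0$ on the edge $uv$ itself. Then $M_2=M_3$ and $\Delta_{uv}=\Delta_u+\Delta_v$. Using $\xi\bar\xi^\top+\bar\xi\xi^\top=2I$, the term of $uv$ becomes
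\[
\frac{M_1+M_2}{\Delta_u\Delta_v}=z_uz_v\,\frac{\sum_{l',m'}\sym_{uv}(l',m')z_{l'}z_{m'}}{(J_u+s\sum_{l'}z_{l'})(J_v+s\sum_{m'}z_{m'})}.
\]
After division by $s^{|T|-2}$, the coefficient therefore tends to a nonzero multiple of
\[
\sum_{l'\in\{x,l\}}\ \sum_{m'\in\{y,m\}}\sym_{uv}(l',m').
\]
These sums determine the symbol by a triangular system, and injectivity persists for small $s\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:point}]
Define $B$ and $C$ by
\[
w_v(z)=\big(z_{v+e_1}-z_{v+e_2},\ z_{v-e_1}-z_{v-e_2}\big),\qquad C_{uv}=\diag(1,-1).
\]
The vectors $b_{vu}$, $u\sim v$, span $\R^2$ even if one of them is omitted. Choose $J\in\mathcal O$ with rationally independent entries, such that Lemma \ref{lem:third} applies to the finitely many spaces used below. These spaces do not depend on $J$. We show that $H_t=H_J+tW(B,C)$ is rigid and regular for small $t>0$.

Let $\Lambda$ be the function $z\mapsto\lambda_z(H_{J+t^2\kappa}+tW')$. As $t\to0$,
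\[
\Psi_t(\kappa,W'):=\big(t^{-2}(\Lambda-E_J),\ t^{-3}\fD\Lambda\big)\longrightarrow\Psi_0(\kappa,W'):=\big(E_\kappa+Q(W'),\ \fD L(W')\big)
\]
in $C^1$ on bounded sets. These maps are invariant under transposition and under the rotations $SO(2)^\Gamma$ about the third axis. Put $x_0=(0,W(B,C))$.

\emph{Step 1: the fibre of $\Psi_0$ through $x_0$.} Let $\Psi_0(\kappa,W(B',C'))=\Psi_0(x_0)$. Lemma \ref{lem:second} gives $\alpha'_{uv}=\alpha_{uv}$ and
\[
|w_v'|^2-|w_v|^2=s_v(m_v^2-J_v^2).
\]
The function $w_v$ vanishes when all spins equal $1$, where $m_v^2>J_v^2$. It also vanishes when $z_{v\pm e_i}=\pm1$ for all $i$, where $m_v^2<J_v^2$. Since $|w'_v|^2\ge0$, it follows that $s_v=0$. The zeros of $w_v$ on the cube span its kernel, so $w'_v=O_vw_v$ for a matrix $O_v$. The values $(2,0)$, $(0,2)$ and $(2,2)$ of $w_v$ show that $O_v$ is orthogonal. Consequently $\kappa=0$. By \eqref{eq:alpha} with $z_uz_v=-1$, each $C'_{uv}$ is symmetric and traceless.

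After a rotation, $O_v\in\{I,\diag(1,-1)\}$ for all $v$. Suppose that both values occur. Consider the tensors $\Theta(B',C'')+s\,\Theta(B,C)$ with $s\in\R$ and all $C''_{uv}$ symmetric and traceless. If the symbol vanishes, then $O_uC''_{uv}O_v=-sC_{uv}$ on each edge. On an edge with $O_u\ne O_v$, the left side has determinant at least $0$, and the right side has determinant $-s^2$. So $s=0$ and $C''=0$. Lemma \ref{lem:third} now contradicts $\fD L(B',C')=\fD L(B,C)$.

Hence, after transposition if necessary, $B'=B$. The symbol is injective on the tensors $\Theta(B,C'')$ with $C''$ arbitrary, so $C'=C$. Thus the fibre consists of the images of $x_0$ under rotations and transposition.

\emph{Step 2: the kernel of $d\Psi_0$ at $x_0$.} Let $(\dot\kappa,\dot B,\dot C)$ lie in the kernel. Lemma \ref{lem:second}, evaluated at $z=(1,\dots,1)$, gives $w_v\cdot\dot w_v=0$ on the cube. Comparing coefficients shows that, after subtracting an infinitesimal rotation,
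\[
\dot w_v=\big(k_v(z_{v+e_1}+z_{v+e_2}),\ k'_v(z_{v-e_1}+z_{v-e_2})\big).
\]
The variation of the symbol is an injective function of $(k,k',\dot C)$. To see this, suppose it vanishes. Take $v=u-e_1$ and add the entries with $l=u+e_1$ and $l=u+e_2$. The two vectors $b_{ul}$ cancel, which leaves $(2k_u,0)\,C_{uv}b_{vm}=0$ for all $m\ne u$. So $k_u=0$. The choice $v=u+e_1$ gives $k'_u=0$, and then $\dot C=0$.

Lemma \ref{lem:third} therefore yields $\dot B=0$ and $\dot C=0$, and hence $\dot\kappa=0$. So the kernel is the tangent space of the rotation orbit. Let $\mathcal A$ be a complementary affine space through $x_0$. It has dimension $r$. For small $t$, the map $\Psi_t$ is an injective immersion on a fixed neighbourhood of $x_0$ in $\mathcal A$. The eigenvalues are simple, so $d\phi$ has rank $r$ at $H_t$. An element of $G$ that fixes $H_t$ fixes the third axis and all $b_{vu}$, and is thus trivial. Hence $H_t$ is regular.

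\emph{Step 3: rigidity.} Let $t\to0$ along a sequence, and let $H'_t\in\cV$ be isospectral to $H_t$. By Theorem \ref{th:ising} and compactness, we may pass to a subsequence and to equivalent Hamiltonians such that $H'_t=H_{J+\kappa}+W'$ with $(\kappa,W')\to0$. Since the values $E_J(z)$ are separated, $\lambda_z(H'_t)=\lambda_z(H_t)$ for every $z$.

The beginning of Step 1, with $B$ and $C$ replaced by zero, shows that $E_\kappa+Q(W')$ vanishes only for $\kappa=0$ and $W'=0$. By homogeneity,
\[
|\kappa|+\norm{W'}^2\lesssim|E_\kappa+Q(W')|\lesssim t^2+|\kappa|\,\norm{W'}^2+\norm{W'}^3 .
\]
So $x_t=(\kappa/t^2,W'/t)$ is bounded, and $\Psi_t(x_t)=\Psi_t(x_0)$. By Step 1 we may assume that $x_t\to x_0$, and after a small rotation that $x_t\in\mathcal A$. Step 2 gives $x_t=x_0$. This excludes a sequence of inequivalent partners.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
Let $\zeta=(0,0,1)^\top$. Write $H(h,K)$ for \eqref{eq:H} with complex coefficients, and $\omega\zeta$ for the fields $h_v=\omega_v\zeta$.

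\emph{Step 1: good pairs.} For $\omega\in\C^\Gamma$ let $S=\{v:\omega_v=0\}$. A \emph{relation} is a nonzero $\epsilon\in\{0,\pm1\}^{\Gamma\setminus S}$ with $\sum_v\epsilon_v\omega_v=0$. Put $P_v=I$ for $v\in S$ and $P_v=\diag(1,1,0)$ otherwise. For a direction $d\in\{\pm e_i\}$, $u_j=u+jd$ and $1\le p\le9$ with $u_p\notin S$, define the \emph{arm}
\[
g_u(d,p)=P_{u_0}K_{u_0u_1}P_{u_1}K_{u_1u_2}\cdots P_{u_{p-1}}K_{u_{p-1}u_p}\zeta .
\]
We call $(\omega,K)$ \emph{good} in the following three cases.
\begin{enumerate}
\item[(I)] $S$ is empty, there is no relation, and $g_u(d,1),g_u(d,2),g_u(d,3)$ span the range of $P_u$ for all $u,d$.
\item[(II)] $|S|\in\{1,2\}$, there is no relation, and $K$ is generic.
\item[(III)] $S$ is empty, there is exactly one relation up to sign, its support has at least three sites, and $K$ is generic.
\end{enumerate}
Generic means outside a proper algebraic set, determined by the conditions below. The spanning condition in (I) fails only in codimension at least two. Indeed, the three arms have the form $b$, $Cb'$, $CC'b''$ in independent variables, and the polynomials $\det(b,Cb')$ and $\det(b,CC'b'')$ are coprime.

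In case (III), let $R$ be the support of the relation if it has at most four sites. In all other situations let $R=\emptyset$. For a good pair and all $u,d$,
\begin{equation}\label{eq:span}
\text{the arms }g_u(d,p)\text{ with }p\le8\text{ and }u_p\notin R\text{ span the range of }P_u .
\end{equation}
In case (III), any two arms are generically independent, as one can arrange $g_u(d,p)=(1,2^{p-1},0)$. In case (II), three consecutive sites $u_j,u_{j+1},u_{j+2}$ with $0\le j\le6$ avoid $S$. The first two arms at $u_j$ then span generically. Spanning passes from $u_{i+1}$ to $u_i$ whenever $K_{u_iu_{i+1}}$ is invertible.

We will prove the following.

\medskip\noindent\emph{Claim. If $(\omega^t,K^t)$ tends to a good pair along a sequence $0\ne t\to0$, then $d\phi$ eventually has rank $r$ at $H(\omega^t\zeta,tK^t)$.}\medskip

The claim implies the theorem. The critical set is an algebraic cone. If its codimension were less than two, it would contain the zero set of a nonconstant homogeneous polynomial $P$. By the claim, $P$ does not vanish at all $H(\omega\zeta,K)$. Write
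\[
P(H(\omega\zeta,tK))=t^k\big(P_0(\omega,K)+O(t)\big),
\]
where $P_0\ne0$ is homogeneous of the same degree as $P$. By Hurwitz's theorem on a suitable line, every zero of $P_0$ is a limit of zeros $(\omega^t,K^t)$ of the left side. So $P_0$ has no good zero.

Take an irreducible factor of $P_0$. If it is not proportional to a form $\sum_v\epsilon_v\omega_v$ with $\epsilon_v\in\{0,\pm1\}$, it has a zero of type (I). If it is such a form with at most two terms, it has a zero of type (II). If it is such a form with at least three terms, it has a zero of type (III). This is a contradiction.

\emph{Step 2: the path expansion.} Fix a good pair $(\omega,K)$. Call $z\in\{\pm1\}^{\Gamma\setminus S}$ \emph{isolated} if no other word gives the same value $\sum_v\omega_vz_v$. For such $z$, the corresponding Riesz projector $\Pi_z(H)$ has rank $2^{|S|}$ and is holomorphic near $H(\omega\zeta,0)$. For $\beta\in\{1,2\}$ put
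\[
F_z^\beta(H)=\beta^{-1}\log\big(2^{-|S|}\Tr\Pi_z(H)e^{\beta H}\big),
\]
on the branch with value $\sum_v\omega_vz_v$ at that point. Its derivative in a direction $A$ is
\begin{equation}\label{eq:HF}
dF_z^\beta(A)=\Tr(A\,\Pi_ze^{\beta H})\big/\Tr(\Pi_ze^{\beta H}).
\end{equation}
Since $\Pi_ze^{\beta H}$ is a polynomial in $H$ of degree less than $2^n$, this vanishes on the kernel of $d\phi$.

Expand $F_z^\beta$ in powers of the couplings. The term of order zero is $\sum_vf_v(h_v)$, where
\[
f_v(h)=z_v\sqrt{h\cdot h}\quad(v\notin S),\qquad f_v(h)=\beta^{-1}\log\cosh\big(\beta\sqrt{h\cdot h}\big)\quad(v\in S).
\]
The other terms are indexed by multisets of edges. Restrictions of isolated words are isolated, and $F_z^\beta$ is additive over uncoupled subsystems. Hence only connected multisets occur, and each term depends only on the spins and fields of its own sites.

By \eqref{eq:HF}, the first order effect of an edge $uv$ that joins two uncoupled subsystems is $(\nabla_{h_u}F)^\top K_{uv}\nabla_{h_v}F$. By induction, the term of a simple path $v_0,\dots,v_k$ is
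\begin{equation}\label{eq:path}
(\nabla f_{v_0})^\top K_{v_0v_1}(\nabla^2f_{v_1})K_{v_1v_2}\cdots(\nabla^2f_{v_{k-1}})K_{v_{k-1}v_k}\nabla f_{v_k}.
\end{equation}
At $h=\omega\zeta$ we have $\nabla f_v=z_v\zeta$ and $\nabla^2f_v=z_vP_v/\omega_v$ for $v\notin S$. For $v\in S$ we have $\nabla f_v=0$ and $\nabla^2f_v=\beta P_v$.

Call $T\subset\Gamma\setminus S$ \emph{free} if the spins outside $T$ can be fixed so that all $2^{|T|}$ resulting words are isolated. Without a relation, every $T$ is free. In case (III), a word is isolated unless it agrees with $\pm\epsilon$ on the support of $\epsilon$. So $T$ is free if two sites of the support lie outside $T$. This holds in particular if $|T|\le3$ and $|T\cap R|\le1$.

Let $T$ be free, and let $\ell$ be the least number of edges in a connected subgraph containing $T$. Then $t^{-\ell}\partial_TF_z^\beta(H(h,tK))$ is holomorphic in $(h,K,t)$, also at $t=0$. Its value at $t=0$ comes from the minimal subgraphs. We call this function of $(h,K)$ a \emph{leading term}, and use the same name for the lowest coefficient in $t$ of any linear combination of the $F_z^\beta(H(h,tK))$.

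If the claim fails, a limit of subspaces of the kernels, in the coordinates $(h,K)$, is a space of dimension $3n+1$ on which the differentials of all leading terms at $(\omega\zeta,K)$ vanish. It therefore suffices to show that every $(\dot h,\dot K)$ annihilated by these differentials is tangent to the orbit of the complexification of $G$. Such tangent vectors may be subtracted freely, so we assume $\dot h_v\in\C\zeta$ for $v\notin S$.

\emph{Step 3: the fields.} The choice $T=\{v\}$ gives $\dot h_v=0$ for $v\notin S$. In case (II), the function $\partial_u(F_z^2-F_z^1)$ has no term of order zero. Its term of order one gives
\[
\sum_{a\in S,\ a\sim u}\dot h_a^\top K_{au}\zeta=0\qquad(u\notin S).
\]
Two sites have at most two common neighbours, and adjacent sites have none. So we can assign three neighbours outside $S$ to each $a\in S$, using no site twice. For generic $K$ the equations therefore force $\dot h_a=0$. Thus $\dot h=0$.

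\emph{Step 4: edges away from $S$.} Let $u\notin S$. Take two arms at $u$ in different directions $d,d'$, with endpoints $x,y\notin R$. The set $T=\{x,u,y\}$ is free. Since all sides have length at least $40$, the only minimal connected subgraph containing $T$ is the union of the two segments. By \eqref{eq:path},
\begin{equation}\label{eq:arms}
\dot g_u(d,p)\cdot g_u(d',q)+g_u(d,p)\cdot\dot g_u(d',q)=0 .
\end{equation}
By \eqref{eq:span}, every linear dependence among these $g_u(d,p)$ also holds among the $\dot g_u(d,p)$. So $\dot g_u(d,p)=A_dg_u(d,p)$ for an endomorphism $A_d$ of the range of $P_u$, and
\begin{equation}\label{eq:skew}
A_d^\top+A_{d'}=0 .
\end{equation}
There are at least three directions, so all $A_d$ equal one antisymmetric matrix. We remove it by an infinitesimal rotation about $\zeta$ at $u$, which does not affect the arms at other sites. For an arm ending at $x\in R$, use $d'=-d$ and $T=\{x,y\}$ with $y\notin R$ to obtain \eqref{eq:arms} again. Hence $\dot g_u(d,p)=0$ for all arms at all $u\notin S$.

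Let $w=u+d$. We have
\begin{equation}\label{eq:rec}
g_u(d,1)=P_uK_{uw}\zeta\quad(w\notin S),\qquad g_u(d,p+1)=P_uK_{uw}\,g_w(d,p).
\end{equation}
If $u,w\notin S$, then \eqref{eq:span} gives $P_u\dot K_{uw}=0$, and by symmetry $\dot K_{uw}P_w=0$. The remaining entry $j_{uw}=\zeta^\top\dot K_{uw}\zeta$ vanishes if $T=\{u,w\}$ is free.

The only exception occurs when $|R|=3$ and $u,w\in R$, which concerns at most two edges. In that case $F_z^1+F_{-z}^1$ has no term of order zero, and its term of order one gives $\sum_{uw}j_{uw}z_uz_w=0$ for all isolated $z$. The products $z_uz_w$ on two edges inside $R$ take three of the four sign patterns, so these entries vanish too. This proves the claim in cases (I) and (III).

\emph{Step 5: edges at $S$.} Let $a\in S$. Straight paths through $a$, with $T$ the pair of endpoints, give \eqref{eq:arms} at $a$ for $d'=-d$. This defines endomorphisms $A_d$ of $\C^3$ that satisfy \eqref{eq:skew} for opposite directions.

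Now let $d,d'$ be perpendicular, and suppose that $a+d$, $a+d'$ and $a'=a+d+d'$ lie outside $S$. Take two arms at $a$ in these directions, and let $T$ consist of all their sites outside $S$. There are exactly two minimal subgraphs: the path through $a$, and the path in which $a$ is replaced by $a'$. The term of the second path is a constant times
\[
\gamma^\top K_{a+d,a'}P_{a'}K_{a',a+d'}\,\gamma',
\]
where each of $\gamma,\gamma'$ is $\zeta$ or an arm at a site outside $S$. Its variation vanishes by Step 4. Hence \eqref{eq:skew} holds for $d,d'$.

The other site of $S$, if any, excludes at most one perpendicular pair, or else the perpendicular pairs containing one fixed direction. The graph of the remaining pairs of directions is connected and contains a triangle. So all $A_d$ again equal one antisymmetric matrix, which we remove by an infinitesimal rotation at $a$. This preserves $\dot h=0$, because $h_a=0$. Now all arms have zero variation. Equations \eqref{eq:rec} and \eqref{eq:span} with $P_a=I$ give $\dot K_{aw}=0$ for all $w\sim a$, and the claim follows.
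\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1: the irregular points.} Let $\cB\subset\cV$ be the closed semialgebraic set of points that are not regular. We show that
\begin{equation}\label{eq:dims}
\dim\cB\le3n+r-2,\qquad\dim\phi(\cB)\le r-2 .
\end{equation}
Put $\Sigma_v=K_{v,v+e_1}K_{v,v+e_1}^\top$, and let $G_v\subset SO(3)$ be the stabilizer of $(h_v,\Sigma_v)$. These pairs depend on disjoint sets of coordinates, and the stabilizer of $H$ lies in $\prod_vG_v$.

If $G_v$ is nontrivial, then $h_v$ is zero or an eigenvector of $\Sigma_v$, a condition of codimension at least $2$. If $\dim G_v=1$, then $\Sigma_v$ also has a repeated eigenvalue, and the codimension is at least $3$. If $\dim G_v=3$, then $h_v=0$ and $\Sigma_v$ is scalar, and the codimension is $8$. So the set where some $G_v$ is nontrivial and $\sum_v\dim G_v=s$ has codimension at least $s+2$. Its orbits have dimension at least $3n-s$, and it therefore satisfies \eqref{eq:dims}. On the rest of $\cB$ the orbits have dimension $3n$, and \eqref{eq:dims} follows from Theorem \ref{th:crit}.

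The set $\cB'=\phi^{-1}(\phi(\cB))$ is closed, because $\phi$ is proper. Outside $\cB$ the fibres of $\phi$ have dimension $3n$, so $\cB'$ also has codimension at least two. Hence $M=(\cV\setminus\cB')/G$ is a real analytic manifold with one connected component for each torus. The map $\phi$ induces an analytic immersion of $M$.

\emph{Step 2: continuation.} Let $\mathcal Z=\{(x,x')\in M^2:\phi(x)=\phi(x')\}$. The first projection $\pi:\mathcal Z\to M$ is proper, since $\phi$ is proper and $\cV\setminus\cB'$ is a union of fibres.

Near $x'$, the immersion parametrizes a submanifold defined by analytic equations. Therefore, near $(x,x')$, the set $\mathcal Z$ is the graph of a continuous map over the common zero set of finitely many analytic functions on a connected neighbourhood of $x$. This zero set is either the whole neighbourhood or a null set. The points of the first kind form an open and closed subset $\mathcal Z_1$ of $\mathcal Z$, on which $\pi$ is a local homeomorphism. The remaining points project to a null set.

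The pairs of equivalent points form finitely many graphs, induced by isomorphisms of tori and by transposition. Each of these graphs is open and closed in $\mathcal Z_1$. The rest of $\mathcal Z_1$ thus has an open and closed image in $M$. The Hamiltonian of Theorem \ref{th:point} is rigid and regular, so it lies outside $\cB'$, and its class is not in that image. Hence the image misses the entire component of $\Gamma$. It follows that almost every $H\in V_\Gamma$ is rigid and regular.

If $\Gamma'$ has dimension less than $D$, then $\dim V_{\Gamma'}\le3n+9(D-1)n<r$. So almost no $H\in V_\Gamma$ has a partner in $V_{\Gamma'}$. The excluded sets are semialgebraic and null, and hence lie in a proper algebraic set $\cN_\Gamma$.

\emph{Step 3: stability.} Let $H\notin\cN_\Gamma$. Choose a small affine slice through $H$, complementary to its orbit. Since $\phi$ is an immersion on the slice, $\norm{H''-H}\lesssim|\phi(H'')-\phi(H)|$ for all $H''$ in it. By Step 2 and properness, every competitor $H'$ with $|\lambda(H')-\lambda(H)|$ sufficiently small lives on a torus isomorphic to $\Gamma$ and is equivalent to such an $H''$. As $\phi$ is a polynomial in $\lambda$, the bound follows.
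\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thermal}]
We use a dimension count in the manner of \cite{So}. The spectra of all competitors form a semialgebraic set $\mathcal Y$ of dimension $r$. For $y\in\mathcal Y\setminus\{\lambda(H)\}$, the function $\beta\mapsto\sum_ie^{-\beta y_i}-\Tr e^{-\beta H}$ is a nonzero exponential sum, and so has finitely many real zeros. Consider the set of all $(y,\beta_0,\dots,\beta_r)$ in which every $\beta_j$ is such a zero. It is definable in the real exponential field, which is o-minimal \cite{Wi}, and it has finite fibres over $\mathcal Y$. So its dimension is at most $r$, and its projection to $\R^{r+1}$ is null. Outside this projection the data determine $\lambda(H)$, and Theorem \ref{th:main} applies.
\end{proof}

\end{document}
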